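\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\G}{\mathcal G}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\pf}{\noindent\underline{Proof}\ }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}
\title{Cone decoupling and local smoothing without loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We remove the factor $N^\e$ from the cone inequality of Wolff \cite{W} and {\L}aba--Wolff \cite{LW}, for all exponents for which it can be removed, and we prove the endpoint form of the local smoothing estimate.

Let $d\ge2$, and let $\Gamma_N$ be the $1$-neighbourhood of the part $N/2\le|\xi|\le2N$ of the forward light cone in $\R^{d+1}$. Cover $S^{d-1}$ by finitely overlapping caps $\Theta$ of diameter about $N^{-1/2}$. Let $f=\sum_\Theta f_\Theta$, where $\widehat{f_\Theta}$ is supported in the sector of $\Gamma_N$ determined by $\Theta$. Put
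\[
p_d=2+\frac4{d-1},\qquad p_0=2+\frac2{d-1}.
\]

\begin{theorem}\label{thm1}
If $p>p_d$, then with $C$ independent of $N$
\begin{equation}\label{l2}
\|f\|_p\le CN^{\frac{d-1}4-\frac{d+1}{2p}}\Big(\sum_\Theta\|f_\Theta\|_p^2\Big)^{1/2},
\end{equation}
and consequently
\begin{equation}\label{lp}
\|f\|_p\le CN^{\frac{d-1}2-\frac dp}\Big(\sum_\Theta\|f_\Theta\|_p^p\Big)^{1/p}.
\end{equation}
Both inequalities are false for $2\le p\le p_d$.
\end{theorem}

With an extra factor $C_\e N^\e$, inequality (\ref{lp}) was proved in \cite{W} for $d=2$, $p>74$, and in \cite{LW} for $d\ge3$, $p>\min(2+\frac8{d-3},2+\frac{32}{3d-7})$. Bourgain and Demeter \cite{BD} proved (\ref{l2}), with the same factor, for $p\ge p_d$. To our knowledge the factor has not previously been removed for any finite $p$, in any dimension.

The closest results concern the paraboloid. The loss-free estimate is known there for periodic functions \cite{B,KV}. For the parabola, Guth, Maldague and Wang \cite{GMW} reduced the loss to a power of a logarithm, and Du \cite{Du} recently proved a loss-free weak type bound at $p=6$ and loss-free decoupling for $p<6$. Theorem \ref{thm1} implies (\ref{l2}) for the paraboloid in $\R^d$, for all $d\ge2$ and $p>p_d$, since the paraboloid is a section of the cone. We do not treat decoupling below $p_d$, where the natural power of $N$ is different, and we do not determine the exact loss at $p_d$.

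Write $\|f\|_{p,\alpha}$ for the norm in the $L^p$ Sobolev space of order $\alpha$. Sogge's local smoothing conjecture \cite{So} is the statement
\begin{equation}\label{LS}
\|e^{it|D|}f\|_{L^{p_0}(\R^d\times[1,2])}\le C_\e\|f\|_{p_0,\e}\quad\text{for all }\e>0.
\end{equation}

\begin{theorem}\label{thm2}
The endpoint estimate
\[
\|e^{it|D|}f\|_{L^p(\R^d\times[1,2])}\le C\|f\|_{p,\alpha},\qquad \alpha=\frac{d-1}2-\frac dp,
\]
holds {\rm(i)} for $p_d<p<\infty$ in every dimension $d\ge2$, and {\rm(ii)} for $p_0<p<\infty$ in every dimension in which {\rm(\ref{LS})} holds.
\end{theorem}

Estimate (\ref{LS}) is a theorem of Guth, Wang and Zhang \cite{GWZ} for $d=2$, and of the recent preprint \cite{O} for all $d$; see also the exposition \cite{Wa}. With these inputs the endpoint estimate holds for all $\frac{2d}{d-1}<p<\infty$. It fails at $p=\frac{2d}{d-1}$ (see \cite{Wa}). Only part (ii) for $d\ge3$ depends on \cite{O}. The endpoint estimate was known for $d\ge4$ and $p>2+\frac4{d-3}$, by Heo, Nazarov and Seeger \cite{HNS}. Whether it holds for any $p$ when $d=2,3$ is recorded as open in \cite{GHLW}.

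As in \cite{W,LW} we estimate the set $X$ where $f$ is within a factor $K$ of its largest possible size. We apply \cite{BD} only to the lowest and the highest scales, each time over a range of ratio $L$. Here $L$ is a power of $K$ and of the unknown best constant, so the loss $L^\e$ can be absorbed; compare Tao's $\e$-removal lemma \cite{T}. Across all the intermediate scales we prove an $L^2$ estimate on $X$ with no loss.

The idea of discarding dense parts of $X$ because they meet few plates, and using $L^2$ on the rest, comes from \cite{HNS}. Pruning at every scale is used in \cite{GMW}. What then obstructs orthogonality is pairs of points lying nearly on a light ray, that is, tangent spheres. We count these with a power saving by the high-low method of \cite{GSW}. Maldague and Ortiz \cite{MO} earlier used decoupling to count tangencies of well-spaced circles.

Section \ref{s1} fixes the notation. In Section \ref{s2} we deduce Theorem \ref{thm1} from Proposition \ref{main}. Section \ref{s3} contains the tangency count, and Section \ref{s4} the proof of the proposition. Section \ref{s5} gives the localization property needed for $p\le p_d$ in Theorem \ref{thm2}, which is proved in Section \ref{s6}.

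\section{Notation and preliminaries}\label{s1}

Put $k=d-1$ and $h=1+\frac k2$, and let $q_d,q_0$ be the exponents conjugate to $p_d,p_0$. Implicit constants may depend on $d,p,\e$, but not on the scales. Constants $C,c$ occurring in exponents do not depend on $\e$. We write $|X|$ for measure or cardinality, and $J$ for an arbitrarily large exponent. The spectrum of a function is the support of its Fourier transform.

After a dilation, a finite splitting and a linear change of variables, the cone is the set $\sigma=0$, $r\approx1$, $\theta\in[0,1]^k$ in the coordinates
\[
\xi=r(1,\theta,\tfrac12|\theta|^2)+(0,0,\sigma).
\]
To $x=(x_1,x',t)\in\R\times\R^k\times\R$ we attach the polynomial
\[
P_x(\theta)=x_1+x'\cdot\theta+\tfrac12t|\theta|^2,\quad\text{so that}\quad x\cdot\xi=rP_x(\theta)+t\sigma.
\]
For each $\theta$ the map $x\mapsto(P_x(\theta),\nabla P_x(\theta),t)$ preserves measure. Let $|x|_{\theta,\rho}$ be the length of the vector $(P_x(\theta),\rho^{-1/2}\nabla P_x(\theta),\rho^{-1}t)$. Each operator $\rho^{-1/2}\partial_{\theta_j}$ acts on this vector by a constant matrix. Hence the norm changes by a bounded factor when $\theta$ moves by $O(\rho^{-1/2})$.

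The \emph{Lorentz rescaling} $x\mapsto\tilde x$ defined by $P_{\tilde x}(v)=P_x(\theta_0+\alpha v)$ satisfies $|\tilde x|_{v,\alpha^2\rho}=|x|_{\theta_0+\alpha v,\rho}$. In particular $[0,1]^k$ may be replaced below by any bounded set.

For $\rho$ a power of $4$, let $\Q_\rho$ consist of the dyadic subcubes $\tau$ of $[0,1]^k$ of side $\rho^{-1/2}$, with centres $\theta_\tau$. The symbol $\E$ denotes an average over cubes. Put $|x|_\tau=|x|_{\theta_\tau,\rho}$. The \emph{plate} $U_\tau=\{|x|_\tau\le1\}$ has measure $\approx\rho^h$ and is dual to the sector
\[
\Gamma_\tau=\{r\approx1,\ \theta\in C\tau,\ |\sigma|\lesssim\rho^{-1}\}.
\]
A kernel $\phi_\tau$ is \emph{adapted} if $\widehat{\phi_\tau}$ is supported in $\Gamma_\tau$ and has bounded derivatives of each order in $(r,\rho^{1/2}\theta,\rho\sigma)$. Then $|\phi_\tau(x)|\lesssim\rho^{-h}(1+|x|_\tau)^{-J}$. Unless stated otherwise, we take
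\begin{equation}\label{kernel}
\widehat{\phi_\tau}=\psi_0(r)\psi_1(\rho^{1/2}(\theta-\theta_\tau))\psi_2(\rho\sigma),
\end{equation}
with bump functions $\psi_i$ equal to $1$ on the spectra under consideration.

For families $F=(F_\tau)_{\tau\in\Q_\rho}$ define
\[
\|F\|_{p,s}=\rho^{-h/p}(\E_\tau\|F_\tau\|_p^s)^{1/s},\qquad
\langle F,G\rangle=\rho^{-h}\,\E_\tau\int F_\tau G_\tau .
\]
In this notation \cite[Theorem 1.2]{BD} says that if $F_\tau$ has spectrum in $\Gamma_\tau$, then
\begin{equation}\label{BD}
\|\E_\tau F_\tau\|_p\lesssim\rho^\e\|F\|_{p,2},\qquad p\ge p_d .
\end{equation}
Inequality (\ref{l2}) is (\ref{BD}) with $\e=0$, and (\ref{lp}) follows from it by H\"older's inequality.

The \emph{coefficients} of a measure $\mu$ at level $\rho$ are
\[
a_\tau(z)=\rho^h\int\phi_\tau(x-z)\,d\mu(x).
\]
They satisfy $\|a\|_{1,1}\lesssim\|\mu\|$ and $\int\E_\tau(F_\tau*\phi_\tau)\,d\mu=\langle F,a\rangle$. Suppose that $|\mu|$ gives mass at most $n$ to every unit ball. Then $\int|g|^pd|\mu|\lesssim n\|g\|_p^p$ for $g$ with bounded spectrum, so (\ref{BD}) and duality give
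\begin{equation}\label{dual}
\|a\|_{q,q}^q\le\|a\|_{q,2}^q\lesssim\rho^\e n^{q-1}\|\mu\|,\qquad q=q_d .
\end{equation}

\section{Proof of Theorem \ref{thm1}}\label{s2}

Let $R$ and $L$ be large powers of $4$ with $L^2\le R$. Here and in Sections \ref{s4} and \ref{s6}, the letters $\omega,\tau',\tau$ denote cubes of $\Q_R,\Q_{R/L},\Q_L$ respectively. Given functions $f_\omega$ with spectra in $\Gamma_\omega$, we write $f=\E_\omega f_\omega$. For any larger dyadic cube $\tau$ we write $f_\tau=\E_{\omega\subset\tau}f_\omega$.

\begin{proposition}\label{main}
There is $c=c(d)\in(0,1)$ such that the following holds for all small $\e>0$, with $V=L^\e$. Given a finite $1$-separated set $X\subset\R^{d+1}$, there are sets $E_\omega\subset\R^{d+1}$, $X_\tau\subset X$ and linear operators $\Pi_\tau$ with these properties.
\begin{itemize}
\item[\rm(a)] $|E_\omega|\lesssim L^{-c}R^h|X|$ for each $\omega$, and $\E_\tau|X\setminus X_\tau|\lesssim L^{-c}|X|$.
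\item[\rm(b)] $\Pi_\tau f_\tau$ vanishes outside $\Omega_\tau=X_\tau+VU_\tau$. For $2\le p,s\le\infty$ the family $\Pi f=(\Pi_\tau f_\tau)$ satisfies $\|\Pi f\|_{p,s}\lesssim V^{(d+1)/p}\|(f_{\tau'})\|_{p,s}$.
\item[\rm(c)] If $f_\omega=g_\omega*\phi_\omega$, where $|g_\omega|\le A_\omega$ and $g_\omega=0$ on $E_\omega$, then $|f_\tau-\Pi_\tau f_\tau|\lesssim L^{-1}\E_{\omega\subset\tau}A_\omega$ on $\Omega_\tau$.
\end{itemize}
\end{proposition}

We assume the proposition for the rest of this section.

\begin{lemma}\label{pairing}
Let $|c_x|\le1$, and let $a$ be the coefficients of $\sum_{x\in X}c_x\delta_x$ at level $L$. Then
\begin{equation}\label{pair1}
|\langle\Pi f,a\rangle|\lesssim L^{C\e}|X|^{1/q_d}\|(f_\omega)\|_{p_d,2}.
\end{equation}
If the $f_\omega$ are as in {\rm(c)} and $\E_\omega A_\omega^2\lesssim1$, then
\begin{equation}\label{pair2}
\sum_xc_xf(x)=\langle\Pi f,a\rangle+O(L^{-c/2}|X|).
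\end{equation}
\end{lemma}

\pf Rescale each $\tau'$ and apply (\ref{BD}) at level $L$. This gives $\|(f_{\tau'})\|_{p_d,2}\lesssim L^\e\|(f_\omega)\|_{p_d,2}$. Now (\ref{pair1}) follows from (b), (\ref{dual}) and H\"older's inequality.

The left side of (\ref{pair2}) equals $\langle(f_\tau),a\rangle$. We have $|f_\tau|\lesssim A_\tau:=\E_{\omega\subset\tau}A_\omega$, and the decay of $\phi_\tau$ gives
\[
L^{-h}\int_{\R^{d+1}\setminus\Omega_\tau}|a_\tau|\lesssim|X\setminus X_\tau|+L^{-1}|X|.
\]
By (c), the error in (\ref{pair2}) is therefore $\lesssim\E_\tau A_\tau(|X\setminus X_\tau|+L^{-1}|X|)$. Apply the Cauchy--Schwarz inequality and (a). \qed

\noindent\underline{Proof of Theorem \ref{thm1}}\ Fix $p_d<p<\infty$, the level $R$, and weights $A_\omega\ge0$ with $\E_\omega A_\omega^2\le1$. Let ${\bf m}$ be the measure on $\Q_R\times\R^{d+1}$ given by ${\bf m}(G)=R^{-h}\E_\omega A_\omega^2|G_\omega|$, and put
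\[
\mathcal Tg=\E_\omega A_\omega\,g_\omega*\phi_\omega .
\]
If $|g|\le1_G$, then H\"older's inequality gives $\|(A_\omega g_\omega)\|_{s,2}^s\le{\bf m}(G)$ for all $s\ge2$.

Let $\mathcal D\ge1$ be the least number such that
\[
|X|\le\mathcal DK^p\,{\bf m}(G)
\]
whenever $K\ge1$, $|g|\le1_G$, and $X$ is a finite $1$-separated subset of $\{|\mathcal Tg|\ge1/K\}$. It is finite by (\ref{BD}). We claim that $\mathcal D\lesssim1$.

Given $K,g,G,X$, let $L$ be the least power of $4$ exceeding $(C_1\mathcal DK^p)^{1/c}$, where $C_1$ is a large constant. We show that
\begin{equation}\label{goal}
|X|\lesssim K^{p_d}L^{C\e}\,{\bf m}(G).
\end{equation}
If $L^2>R$, this follows from (\ref{BD}) at $p_d$. Otherwise apply the proposition to $X$, and let $E=\{(\omega,z):z\in E_\omega\}$. Since ${\bf m}(E)\lesssim L^{-c}|X|$, the definition of $\mathcal D$ shows that $|\mathcal T(1_Eg)|\ge1/(2K)$ at no more than $C\mathcal D(2K)^pL^{-c}|X|\le|X|/2$ points of $X$. Hence $f=\mathcal T(g-1_Eg)$ satisfies $\sum_xc_xf(x)\ge|X|/(4K)$ for suitable $|c_x|\le1$. By Lemma \ref{pairing},
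\[
|X|/K\lesssim L^{C\e}|X|^{1/q_d}\,{\bf m}(G)^{1/p_d}+L^{-c/2}|X| .
\]
The last term can be absorbed by the choice of $L$, and (\ref{goal}) follows.

For small $\e$ we have $L^{C\e}\lesssim\mathcal D^{1/2}K^{p-p_d}$. So (\ref{goal}) yields $\mathcal D\lesssim\mathcal D^{1/2}$, which proves the claim.

Thus $\mathcal T$ is of restricted weak type $(p,p)$ for every $p>p_d$, uniformly in $R$ and in the weights. It is also bounded on $L^\infty$. By the Marcinkiewicz theorem it maps $L^p({\bf m})$ to $L^p$ for every $p>p_d$. Given $f_\omega$ with $\E_\omega\|f_\omega\|_p^2=1$, take $A_\omega=\|f_\omega\|_p$ and $g_\omega=f_\omega/A_\omega$. We obtain $\|f\|_p\lesssim R^{-h/p}$, which is (\ref{l2}). The case $p=\infty$ is trivial.

For the negative statement we use Bourgain's example \cite{B}. Let $R=M^2$ and $f(x)=\psi(x/R)\sum_{n\in\{1,\dots,M\}^k}e^{iP_x(n/M)}$, where $\psi$ is a Schwartz function with small spectrum and $|\psi|\ge1$ on a large ball. By periodicity, (\ref{lp}) would imply
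\[
\int_{[0,1]^{k+1}}\Big|\sum_ne^{2\pi i(n\cdot y+|n|^2s)}\Big|^pdy\,ds\lesssim M^{kp-k-2}.
\]
For $p<p_d$ this is false, since the left side is at least $M^{kp/2}$. Let $p=p_d$, let $q\le M^{1/2}$ be odd, and let $(a,q)=1$ and $b\in\{1,\dots,q\}^k$. By the evaluation of Gauss sums, the sum has size $\gtrsim M^kq^{-k/2}$ on the box $|y-b/q|\le c/M$, $|s-a/q|\le c/M^2$. These boxes are disjoint, so the integral is
$\gtrsim M^{kp-k-2}\sum_q\varphi(q)q^{-2}\gtrsim M^{kp-k-2}\log M$. \qed

\section{A geometrical lemma}\label{s3}

Let $\nu$ be a finite positive measure on $\R^{d+1}$ and let $\rho\ge1$. For $1\le\la\le\la'$ put
\[
m^M_{\la,\la'}(x,\theta)=\int\Big(1+\frac{|P_{x-z}(\theta)|}{\la'^2}+\frac{|\nabla P_{x-z}(\theta)|}{\la\rho^{1/2}}+\frac{|t_x-t_z|}\rho\Big)^{-M}d\nu(z),
\]
and $m^M_\la=m^M_{\la,\la}$. Thus $m_1^M$ is the mass of a plate, and $m_\la^M$ is the mass of a box of the same length which is $\la$ times as wide and $\la^2$ times as thick. Let $M_0=d+2$.

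\begin{lemma}\label{tangency}
There is $C_0=C_0(d)\ge1$ with the following property. Let $b\ge2$, $\Lambda=b^{C_0}$ and $\rho\ge\Lambda^4$. Call $(x,\theta)$ \emph{light} if $m_\la^{M_0}(x,\theta)\lesssim(b\la^2)^{5/4}$ for both $\la=1$ and $\la=\Lambda$. Let $\G$ be the set of triples $(x,y,\theta)$ with $|\theta|\lesssim1$ such that $(x,\theta)$ and $(y,\theta)$ are light and
\[
|x-y|_{\theta,\rho}\le b,\qquad|t_x-t_y|\ge\rho/b^2 .
\]
Then the measure $\pi=\nu\times\nu\times d\theta$ satisfies $\pi(\G)\lesssim b^{-1}\|\nu\|$.
\end{lemma}

The idea is that if $\G$ were large, then the mass of the boxes would have to grow at least like $\la^3$, whereas lightness allows only $\la^{5/2}$.
\medskip

\pf Cut the range of $\theta$ into cubes of side $\Lambda^2\rho^{-1/2}$ and rescale each of them. This reduces us to the case $\rho=\Lambda^4$. Put $i_0=2k+6$, $I=6i_0+2$ and $S=\Lambda^{1/I}$. In this proof $A\lessapprox B$ means $A\lesssim b^CB$ with $C$ independent of $C_0$. Lightness for $\la=1$ gives
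\begin{equation}\label{marginal}
\int_\G F(x,\theta)\,d\pi\lessapprox\iint F\,d\nu\,d\theta\qquad(F\ge0).
\end{equation}

We may perform two operations a bounded number of times. We may remove from $\G$ a set which is symmetric in $x,y$ and has measure $\lesssim b^{-1}\|\nu\|$. We may also restrict $\nu$ to a set containing all the points which still occur in $\G$. We claim that for $i=I,I-1,\dots,i_0$ we can arrange in this way that
\begin{equation}\label{chain}
m^M_{S^i}(x,\theta)\lessapprox S^{5I/2-3(I-i)}\ \text{ on }\G,\qquad M=M_0+(I-i)(k+2).
\end{equation}
For $i=i_0$ the right side is $S^{-1}$. Then for each $(x,\theta)$ the remaining points $y$ have mass $\lessapprox S^{-1}$, so that $\pi(\G)\lessapprox S^{-1}\|\nu\|$. This proves the lemma if $C_0$ is large.

For $i=I$, (\ref{chain}) holds by lightness. Now let $\la=S^i$ with $i_0\le i<I$, let $\la'=S\la$, and suppose that $m^M_{\la'}\le n$ on $\G$. Put $M'=M+k+1$. We must arrange that $m_\la^{M'+1}\lessapprox S^{-3}n$ on $\G$.

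\smallskip
\emph{Step 1: narrow boxes.} We show that for $1\le\kappa\le\la'$
\begin{equation}\label{narrow}
\int_\G m^{M'}_{\kappa,\la'}(x,\theta)\,d\pi\lessapprox(\kappa/\la')^kn\|\nu\| .
\end{equation}
For $(x,y,\theta)\in\G$, the weights centred at $x$ and at $y$ agree up to powers of $b$. Every $z$ satisfies $|t_z-t_x|\ge\rho/(2b^2)$ or $|t_z-t_y|\ge\rho/(2b^2)$. By symmetry we may therefore keep only those $z$ with $|t_z-t_x|\ge\rho/(2b^2)$.

Fix $x$. Cover the $\theta$ which occur with $x$ in $\G$ by $\lesssim(\la'\rho^{-1/2})^{-k}$ balls of radius $\la'\rho^{-1/2}$, each centred at such a point $\theta_0$. On one of these balls, the weight defining $m^{M'}_{\kappa,\la'}(x,\theta)$ is at most a constant times the weight defining $m^M_{\la'}(x,\theta_0)$, multiplied by
\[
\big(1+|\nabla P_{x-z}(\theta)|/(\kappa\rho^{1/2})\big)^{-k-1}.
\]
Since $\nabla P_{x-z}(\theta)=x'-z'+(t_x-t_z)\theta$, the integral of this factor in $\theta$ is $\lessapprox(\kappa\rho^{-1/2})^k$. Integrate in $z$, sum over the balls and use (\ref{marginal}) to obtain (\ref{narrow}).

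Apply Chebyshev's inequality to (\ref{narrow}) with $\kappa=\la$ and with $\kappa=1$. After a removal we have, on $\G$,
\begin{equation}\label{after}
m^{M'}_{\la,\la'}\lessapprox S^{-k}n,\qquad m^{M'}_{1,\la'}\lessapprox\la'^{-k}n .
\end{equation}
Since $\la^2\le\rho^{1/2}$, we have $\nu(B(x,\la^2))\lesssim m^{M'}_{1,\la'}(x,\theta)$. So after restricting $\nu$, every ball of radius $\la^2$ has mass at most $n_*$, where $n_*\lessapprox\la'^{-k}n$.

\smallskip
\emph{Step 2: high and low frequencies.} Dilate space by $\la^{-2}$ and put $\rho_1=\rho/\la^2\ge S^4$. Unit balls now have mass at most $n_*$, and $m:=m_\la^{M'+1}$ is comparable to $\nu*w_\theta$, where
\[
w_\theta(x)=w(P_x(\theta),\rho_1^{-1/2}\nabla P_x(\theta),\rho_1^{-1}t).
\]
Here $w(z)\approx(1+|z|)^{-M'-1}$ is chosen with bounded spectrum. Split $w=w^{lo}+w^{hi}$ by a smooth cutoff to $|\zeta_1|\lesssim S^{-2}$ in the first frequency variable. Then
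\[
|w^{lo}(z)|\lesssim S^{-2}(1+S^{-2}|z_1|+|(z',t)|)^{-M'},\quad\text{so}\quad|\nu*w_\theta^{lo}|\lesssim S^{-2}m^{M'}_{\la,\la'} .
\]

Decompose $w^{hi}$ into pieces with $|\zeta_1|\approx s$, where $s$ is dyadic and $S^{-2}\lesssim s\lesssim1$. The corresponding piece of $w_\theta^{hi}$ has $L^1$ norm $\lesssim\rho_1^h$. Its frequencies have the form
\[
\zeta_1(1,\theta,\tfrac12|\theta|^2)+\rho_1^{-1/2}(0,\zeta',\zeta'\cdot\theta)+\rho_1^{-1}(0,0,\zeta_{d+1}),\qquad|\zeta|\lesssim1 .
\]
These lie in $\pm s\Gamma_\tau$, where $\tau\ni\theta$ is a cube of level $\approx s^2\rho_1$. Apply (\ref{dual}) at that level, after a dilation by $s$. With $q=q_d$ we get
\begin{equation}\label{high}
\rho_1^{-h}\int\|\nu*w_\theta^{hi}\|_q^q\,d\theta\lesssim\rho^\e\sum_s(s^{-2h}n_*)^{q-1}\|\nu\|\lessapprox(S^{4h}n_*)^{q-1}\|\nu\| .
\end{equation}

Let $Z_\theta$ be the set of $x$ where $m\ge CS^{-2}m^{M'}_{\la,\la'}+n_1$, with $C$ large and $n_1$ to be chosen. Both $m$ and $m^{M'}_{\la,\la'}$ are constant up to bounded factors on translates of $U=\{|x|_{\theta,\rho_1}\le1\}$. Hence $n_1\lesssim m\lesssim|\nu*w_\theta^{hi}|$ on $Z_\theta+U$, and
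\[
\nu(Z_\theta)\lesssim\rho_1^{-h}\int_{Z_\theta+U}m\lesssim\rho_1^{-h}n_1^{1-q}\|\nu*w_\theta^{hi}\|_q^q .
\]
Take $n_1=b^CS^{4h}n_*$. By (\ref{marginal}) and (\ref{high}) we may remove the triples for which $x$ or $y$ lies in $Z_\theta$. On the remaining triples (\ref{after}) gives
\[
m\lessapprox(S^{-2-k}+S^{4h}\la'^{-k})\,n\lesssim S^{-3}n,
\]
because $\la'\ge S^{i_0+1}=S^{4h+3}$. This proves (\ref{chain}). \qed

\section{Proof of Proposition \ref{main}}\label{s4}

Let $\rho$ run over the powers of $2$ in $[L,R/L]$. Put
\[
b=b_\rho=\min(\rho,R/\rho)^{1/(4C_0)},\qquad\Lambda=b^{C_0}.
\]
For each $\delta>0$ we have $\sum_\rho b_\rho^{-\delta}\lesssim L^{-\delta/(4C_0)}$. This is the reason why there will be no loss.

\smallskip
\emph{The cutoffs.} Define
\[
n_\rho(x,\theta)=\sum_{\la\in\{1,\Lambda\}}(b\la^2)^{-5/4}\sum_{y\in X}\Big(1+\frac{|x-y|^2_{\theta,\rho/\la^2}}{(b\la^2)^2}\Big)^{-M_0/2}.
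\]
Since $\la^{-2}|x|_{\theta,\rho/\la^2}\le|x|_{\theta,\rho}$, we have
\begin{equation}\label{slow}
|\partial_\theta^jn_\rho|\lesssim\rho^{|j|/2}n_\rho,\qquad\Big|\log\frac{n_\rho(x,\theta)}{n_\rho(y,\theta)}\Big|\lesssim\frac{|x-y|_{\theta,\rho}}b .
\end{equation}
If $n_\rho(x,\theta)\lesssim1$, then $(x,\theta)$ is light for the counting measure on $X$. Moreover,
\begin{equation}\label{count}
|\{y\in X:\ n_\rho(y,\theta)\lesssim1,\ |y-z|_{\theta,\rho}\le b\}|\lesssim b^{5/4}\quad\text{for every }z,
\end{equation}
as one sees by evaluating $n_\rho$ at any one point of this set.

Fix a smooth function $\gamma$ equal to $0$ on $[0,1]$ and to $\pi/2$ on $[2,\infty)$. Put
\[
\gamma_\rho=\gamma(n_\rho),\qquad\chi_\rho=\prod_{L\le\rho'\le\rho}\cos\gamma_{\rho'},\qquad\chi=\chi_{R/L}.
\]
Each factor is at most $1$ in absolute value. So (\ref{slow}), the Leibniz rule and a geometric series give $|\partial_\theta^j\chi_\rho|\lesssim\rho^{|j|/2}$, however many factors there are. Also $\chi_\rho=0$ wherever $n_\rho\ge2$. We write $\chi(x,D)$ for the Fourier multiplier $\chi(x,\theta(\xi))$, with $x$ as a parameter.

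\smallskip
\emph{The sets $E_\omega$ and $X_\tau$.} Call $x\in X$ \emph{heavy} for $\omega$ if $n_\rho(x,\theta)\ge1$ for some $\rho$ and some $\theta$ in the angular support of $\widehat{\phi_\omega}$. Let $E_\omega$ be the union of the sets $x+V^2U_\omega$ over all heavy $x$.

We have $b\Lambda\rho^{1/2}\le R^{1/2}$ and $b\rho\le R$. Hence at each $z\in E_\omega$ the function
\[
\sum_{\rho,\la}(b\la^2)^{-5/4}\sum_{y\in X}\Big(1+\frac{|P_{z-y}(\theta_\omega)|}{b\la^2}+\frac{|\nabla P_{z-y}(\theta_\omega)|}{R^{1/2}}+\frac{|t_z-t_y|}R\Big)^{-M_0}
\]
is $\gtrsim V^{-2M_0}$. Its integral is $\lesssim\sum_\rho b_\rho^{-1/4}R^h|X|$. This proves the first part of (a) for small $\e$.

Let $T_\rho(x,\theta)$ be the number of $y\in X$ such that $(x,y,\theta)$ belongs to the set $\G$ of Lemma \ref{tangency}, taken with the parameters $\rho$, $b_\rho$ and the counting measure on $X$. Put
\[
X_\tau=\Big\{x\in X:\ \sum_\rho L^{k/2}\int_{C\tau}T_\rho(x,\theta)\,d\theta\le1\Big\}.
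\]
By the lemma, $\E_\tau|X\setminus X_\tau|\lesssim\sum_\rho b_\rho^{-1}|X|$. This completes the proof of (a).

\smallskip
\emph{The operators.} Let $Y$ be a maximal subset of $X_\tau$ which is $1$-separated in the norm $|\cdot|_\tau$. For $z\in\Omega_\tau$ choose, measurably, a point $x(z)\in Y$ with $|z-x(z)|_\tau\le2V$. Define
\[
\Pi_\tau F(z)=1_{\Omega_\tau}(z)\,\big(\chi(x(z),D)F\big)(z).
\]

To prove (c), let $z\in\Omega_\tau$, $x=x(z)$ and $\omega\subset\tau$. The kernel $(1-\chi(x,D))\phi_\omega$ is adapted to $\omega$, and it vanishes unless $x$ is heavy for $\omega$. In that case $g_\omega=0$ on $z+VU_\omega$. So the convolution of $g_\omega$ with this kernel is $O(V^{-J}A_\omega)$ at $z$, and (c) follows.

\smallskip
\emph{A Bessel inequality.} We claim that if $F$ has spectrum in $\{r\approx1,\ \theta\in C\tau,\ |\sigma|\lesssim L/R\}$, then
\begin{equation}\label{bessel}
\sum_{x\in Y}|(\chi(x,D)F)(x)|^2\lesssim L^{-k/2}\,\frac LR\,\|F\|_2^2 .
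\end{equation}
Let $\Delta(t)=(1-|t|)_+$, and let $\psi(r,\theta)\ge0$ be a bump function equal to $1$ for $r\approx1$, $\theta\in C\tau$. For $x,y\in Y$ put
\[
K_\rho(x,y)=\Delta\Big(\frac{t_x-t_y}\rho\Big)L^{k/2}\iint\psi\,\chi_\rho(x,\theta)\chi_\rho(y,\theta)e^{irP_{x-y}(\theta)}dr\,d\theta .
\]
The Fourier transform of $\Delta$ is nonnegative, and is $\gtrsim1$ on $[-1,1]$. By duality and Plancherel's theorem, (\ref{bessel}) follows if the matrix $K_{R/L}$ is bounded on $\ell^2(Y)$. (Here we cover the range of $\sigma$ by $O(1)$ intervals of length $L/R$.)

Integration by parts gives $|K_L(x,y)|\lesssim(1+|x-y|_\tau)^{-J}$, so $\|K_L\|\lesssim1$. To pass from $\rho$ to $2\rho$, write $\gamma_x=\gamma_{2\rho}(x,\theta)$ and $t=t_x-t_y$. We use the identity
\[
\cos\gamma_x\cos\gamma_y=\cos(\gamma_x-\gamma_y)-\sin\gamma_x\sin\gamma_y,
\]
as in the IMS localization formula. The term with the sines produces a positive semidefinite matrix, namely the entrywise product of a Gram matrix with $\Delta(t/2\rho)$. Hence $K_{2\rho}\le K_\rho+\mathcal E_\rho$ as quadratic forms, where
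\[
\mathcal E_\rho(x,y)=L^{k/2}\iint\psi\,e_{xy}(\theta)\,e^{irP_{x-y}(\theta)}dr\,d\theta,
\]
\[
e_{xy}=\chi_\rho(x,\theta)\chi_\rho(y,\theta)\big[\Delta(t/2\rho)\cos(\gamma_x-\gamma_y)-\Delta(t/\rho)\big].
\]
The amplitude $e_{xy}$ vanishes for $|t|>2\rho$ and satisfies $|\partial_\theta^je_{xy}|\lesssim\rho^{|j|/2}$. By (\ref{slow}),
\[
|e_{xy}|\lesssim|t|/\rho+b^{-2}|x-y|^2_{\theta,\rho}.
\]
Cut the $\theta$ integral smoothly into pieces of diameter $\rho^{-1/2}$. On each piece we may either use this bound or integrate by parts. We obtain
\[
|\mathcal E_\rho(x,y)|\lesssim L^{k/2}\int\min\Big\{\frac{|t|}\rho+\frac{|x-y|_{\theta,\rho}^2}{b^2},\ (1+|x-y|_{\theta,\rho})^{-J}\Big\}\,d\theta ,
\]
where the integral is over those $\theta\in C\tau$ with $n_\rho(x,\theta),n_\rho(y,\theta)\lesssim1$.

Fix $x$ and $\theta$, and sum the integrand over $y$, using (\ref{count}).
\begin{itemize}
\item The $y$ with $|x-y|_{\theta,\rho}>b^{1/8}$ contribute $O(b^{-1})$, by the rapid decay.
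\item Those with $|x-y|_{\theta,\rho}\le b^{1/8}$ and $|t|<\rho/b^2$ contribute $O(b^{5/4}b^{-7/4})$.
\item Each remaining $y$ contributes $O(1)$ and is counted by $T_\rho(x,\theta)$.
\end{itemize}
Since $Y\subset X_\tau$, it follows that
\[
\sum_\rho\sum_{y\in Y}|\mathcal E_\rho(x,y)|\lesssim\sum_\rho b_\rho^{-1/2}+1\lesssim1\qquad(x\in Y).
\]
The matrices $\mathcal E_\rho$ are Hermitian, so Schur's test gives $\|\sum_\rho\mathcal E_\rho\|\lesssim1$. Since $0\le K_{R/L}\le K_L+\sum_\rho\mathcal E_\rho$, this proves (\ref{bessel}).

\smallskip
\emph{Proof of} (b). It suffices to show, for each $\tau$ and for arbitrary $f_{\tau'}$ with spectra in $\Gamma_{\tau'}$, that
\begin{equation}\label{interp}
L^{-h/p}\|\Pi_\tau\E_{\tau'\subset\tau}f_{\tau'}\|_p\lesssim V^{(d+1)/p}(R/L)^{-h/p}\big(\E_{\tau'\subset\tau}\|f_{\tau'}\|_p^2\big)^{1/2}.
\end{equation}
For $p=\infty$ this holds because $\chi(x,D)\phi_{\tau'}$ is adapted to $\tau'$. For $p=2$ let $F=\E_{\tau'\subset\tau}f_{\tau'}$. Apply (\ref{bessel}) to $F(\cdot+y)$ and integrate over $y\in2VU_\tau$ to get
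\[
L^{-h}\|\Pi_\tau F\|_2^2\lesssim V^{d+1}L^{-k/2}(L/R)\|F\|_2^2 .
\]
By orthogonality $\|F\|_2^2\lesssim(L^2/R)^{k/2}\E_{\tau'\subset\tau}\|f_{\tau'}\|_2^2$, and (\ref{interp}) follows for $p=2$. The other $p$ follow by complex interpolation, applied to the operator $(g_{\tau'})\mapsto\Pi_\tau\E_{\tau'\subset\tau}(g_{\tau'}*\phi_{\tau'})$. \qed

\section{A localization property}\label{s5}

In this section we assume (\ref{LS}) and write $p=p_0$, $q=q_0$. Note that $(k+1)/p=k/2$. Our aim is a substitute for (\ref{dual}) at the exponent $q_0$, valid for one-dimensional sets. We first record two other forms of (\ref{LS}). For $\xi=(\xi_1,\xi')\in\R^d$ put
\[
\Phi_\alpha(\xi)=\alpha^{-2}(|(\xi_1,\alpha\xi')|-\xi_1)\quad(0<\alpha\le1),\qquad\Phi_0(\xi)=|\xi'|^2/(2\xi_1).
\]

\begin{lemma}\label{forms}
{\rm(i)} If $u$ has spectrum in $\{\xi_1\approx1,\ |\xi'|\lesssim1\}$, then uniformly in $0\le\alpha\le1$ and $T\ge1$
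\[
\|e^{it\Phi_\alpha(D)}u\|_{L^p(\R^d\times[-T,T])}\lesssim T^{1/p+\e}\|u\|_p .
\]
{\rm(ii)} Let $\varphi$ be a Schwartz function on $\R$ with spectrum in $\{|r|\approx1\}$. Let $\mu$ be supported in a ball of radius $\ell\ge1$, with $|\mu|$ giving mass at most $n$ to unit balls. Then
\[
\int_{|\theta|\lesssim1}\int_\R\Big|\int\varphi(P_x(\theta)-s)\,d\mu(x)\Big|^qds\,d\theta\lesssim\ell^\e n^{q-1}\|\mu\| .
\]
\end{lemma}

\pf By scaling and summing over dyadic time intervals, (\ref{LS}) gives $\|e^{it|D|}u\|_{L^p(|t|\le R)}\lesssim R^{1/p+\e}\|u\|_p$ for $u$ with spectrum in $\{|\xi|\approx1\}$. Let $\alpha\ge\alpha_0:=T^{-1/2}$. Apply this estimate with $R=T/\alpha^2\le T^2$ to data in a sector of aperture $\alpha$, and change variables linearly. This gives (i). If $\alpha<\alpha_0$, then $\Phi_\alpha-\Phi_{\alpha_0}$ and its derivatives are $O(1/T)$ on the spectrum. So for $|t|\le T$ the two propagators differ by a uniformly bounded $L^p$ multiplier, and (i) holds in this case too.

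For (ii) we may assume that the ball is centred at $0$ and that $\widehat\varphi$ is supported in $r>0$. Let $G(\theta,s)$ be supported in $|\theta|\lesssim1$, and put $g(z)=\int(\varphi*G)(\theta,P_z(\theta))\,d\theta$, the convolution being in $s$. It suffices to prove that
\[
\|g\|_{L^p(B(0,\ell))}\lesssim\ell^\e\|G\|_p.
\]
Indeed, the derivatives of $g$ have the same form, so (ii) then follows by Sobolev embedding on unit balls and duality.

Put $T=2\ell$, $\widehat{\varphi_1}=r^{-k/2}\widehat\varphi$ and $u(y)=(\varphi_1*G)(y'/T,\,y_1+|y'|^2/2T)$. The formula for the Schr\"odinger kernel in the variable $x'$ gives
\[
e^{it\Phi_0(D)}u(x)=c\,(T^2/t)^{k/2}g(z),\qquad z=\Big(x_1-\frac{|x'|^2}{2t},\ \frac{Tx'}t,\ T-\frac{T^2}t\Big).
\]
For $|z|\le\ell$ we have $t\approx T$ and $|x'|\lesssim T$, and the Jacobian is $\approx1$. Since $u$ is supported in $|y'|\lesssim T$, the frequencies $|\xi'|\ge C$ contribute $O(T^{-J}\|u\|_p)$ there, by integration by parts. Now (i) with $\alpha=0$ gives $T^{k/2}\|g\|_{L^p(B(0,\ell))}\lesssim T^{(k+1)/p+\e}\|G\|_p$, as required. \qed

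\begin{proposition}\label{bottom}
There is $c=c(d)>0$ such that the following holds for all small $\e>0$. Let $H$ be a large power of $2$, and put $I=\lceil2/\e\rceil+1$, $L=H^{2I+4}$ and $b=H^{1/(4C_0)}$. Let $X$ be a finite set with
\begin{equation}\label{onedim}
|X\cap B(x,r)|\le b^{1/2}r\quad\text{for all $x$ and }1\le r\le L^2 .
\end{equation}
If $|c_x|\le1$, then the coefficients of $\sum_{x\in X}c_x\delta_x$ at level $L$ can be written as $a'+a''$, where
\[
\|a'\|_{q,q}\lesssim H^{C\e}|X|^{1/q},\qquad\|a''\|_{1,1}\lesssim H^{-c}|X| .
\]
\end{proposition}

\pf Put $V=H^{\e^2}$, $w_i=H^{i+2}$ and $\rho_i=w_i^2$, so that $L=\rho_I$. Logarithms of $H$, and the losses $\ell^\e$ in Lemma \ref{forms} (used with a much smaller $\e$), are $\lesssim V$.

Call a family \emph{negligible} if its $\|\cdot\|_{1,1}$ norm is $\lesssim H^{-c}|X|$. Say that it is \emph{controlled by} $Z$ if it is the sum of a negligible family and one with $\|\cdot\|_{q,q}\lesssim Z|X|^{1/q}$. For families with an additional index $B$ we take the $\ell^1$, respectively $\ell^q$, sum of the norms over $B$.

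At each level, the contribution to $a_\tau(z)$ of the points with $|x-z|_\tau>V$ is negligible, even with absolute values inside the sum. In particular we may cut space into cubes of side $L^2$, and assume that $X$ lies in one of them.

\smallskip
\emph{Step 1: slabs.} Put $\varrho_\beta(\theta,s)=\beta^{-1}|\{y\in X:|P_y(\theta)-s|\le\beta\}|$. Call $(x,\theta)$ \emph{regular} if $\varrho_\beta(\theta,P_x(\theta))\le b$ for all $\beta\ge1$. We claim that
\begin{equation}\label{regular}
\sum_{x\in X}|\{\theta\in[0,1]^k:(x,\theta)\text{ is not regular}\}|\lesssim H^{-c}|X| .
\end{equation}
(This is a restricted projection estimate of the kind proved in \cite{KOV,PYZ}.)

Only dyadic $\beta\lesssim L^2$ matter. Majorize $\varrho_\beta$ by a smooth version with frequencies $O(1/\beta)$ in $s$, and decompose this into pieces with frequencies $\approx1/\beta'$, where $\beta\lesssim\beta'\le L^2$. The remainder is $O(b^{1/2})$ pointwise and $O(|X|)$ in $L^1$. To each piece apply Lemma \ref{forms}(ii), after a dilation by $1/\beta'$, with $n\approx b^{1/2}\beta'$. This gives $\iint\varrho_\beta^q\lesssim V^Cb^{(q-1)/2}|X|$. Since
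\[
\sum_x\varrho_\beta(\theta,P_x(\theta))^{q-1}\lesssim\int\varrho_{2\beta}(\theta,s)^q\,ds,
\]
Chebyshev's inequality gives (\ref{regular}).

\smallskip
\emph{Step 2: most plates meet $X$ in one cluster.} Fix $0\le i\le I$. Consider the triples $(x,y,\theta)\in X\times X\times[0,1]^k$ such that $(x,\theta)$ and $(y,\theta)$ are regular, $|x-y|_{\theta,\rho_i}\lesssim V$ and $|x-y|\ge w_{i+1}$. We claim that their measure is $\lesssim H^{-c}|X|$.

Such a triple has $w_{i+1}\lesssim|t_x-t_y|\lesssim V\rho_i$. Sort the triples dyadically, so that
\[
|t_x-t_y|\approx T,\qquad\max(|\nabla P_{x-y}(\theta)|,T^{1/2})\approx v\lesssim Vw_i .
\]
Put $\beta=v^2/T\gtrsim1$ and $\rho=T^2/v^2$; then $\rho\ge H=b^{4C_0}$. Apply Lemma \ref{tangency} to $\nu=\beta^{-1}\sum_{x\in X}\delta_{x/\beta}$. Regularity gives $m_\la^{M_0}(x/\beta,\theta)\lesssim b\la^2$, and likewise for $y$. Hence $(x/\beta,y/\beta,\theta')\in\G$ whenever $|\theta'-\theta|\le\rho^{-1/2}$. The number of pairs $(x,y)$ which occur is therefore $\lesssim\rho^{k/2}\beta b^{-1}|X|$.

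For each pair, $\theta$ lies within $O(\rho^{-1/2})$ of the critical point of $P_{x-y}$. If $v\gg T^{1/2}$, the condition $|P_{x-y}(\theta)|\lesssim V$ further confines $\theta$ to a shell of thickness $O(V/v)$. In either case the admissible $\theta$ have measure $\lesssim V\beta^{-1}\rho^{-k/2}$. Summing over $T$ and $v$ proves the claim.

For $\tau\in\Q_{\rho_i}$, call $x$ \emph{good} if $(x,\theta)$ is regular for at least two thirds of the $\theta\in\tau$. Call $x$ \emph{exceptional} if it is not good, or if there is a good $y$ with $|x-y|_\tau\le2V$ and $|x-y|\ge w_{i+1}$. By (\ref{regular}) and the claim, the average over $\tau$ of the number of exceptional points is $\lesssim H^{-c}|X|$. So they contribute negligibly to the coefficients.

Let $\mathcal B_i$ be the family of dyadic cubes of side $w_{i+1}$. For any set $B$, let $a_i^B$ be the coefficients of $\sum_{x\in X\cap B}c_x\delta_x$ at level $\rho_i$. The non-exceptional points with $|x-z|_\tau\le V$ lie in $O(1)$ cubes of $\mathcal B_i$. Hence, for $B\in\mathcal B_{i+1}$ or $B=\R^{d+1}$,
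\begin{equation}\label{merge}
|a_i^B|\lesssim\max_{B'\in\mathcal B_i,\ B'\subset B}|a_i^{B'}|+e^B,\qquad\text{with }(e^B)\text{ negligible}.
\end{equation}

\smallskip
\emph{Step 3: induction on $i$.} Let $C_1$ be a large constant. For $B\in\mathcal B_i$ and $\tau\in\Q_{\rho_i}$, let $n_i^B(\tau,z)$ be the number of $x\in X\cap B$ with
\[
|P_{z-x}(\theta_\tau)|\le C_1^{i+1}H,\qquad|\nabla P_{z-x}(\theta_\tau)|\le V^2w_i .
\]
Let $\mathcal M_i^B=\{(\tau,z):n_i^B(\tau,z)\le H^{(i-1)\e}\}$. We claim that
\begin{equation}\label{induct}
(1_{\mathcal M_i^B}\,a_i^B)_{B\in\mathcal B_i}\quad\text{is controlled by }V^{Ci}H^\e .
\end{equation}
For $i=0$ this family is negligible, because $n_0^B=0$ on $\mathcal M_0^B$.

Assume (\ref{induct}) for $i$. Let $B\in\mathcal B_{i+1}$, and let $\tau'\subset\tau$ with $\tau'\in\Q_{\rho_{i+1}}$. By (\ref{kernel}),
\[
a^B_{i+1,\tau'}=H^{2h}\,a^B_{i,\tau}*\tilde\phi_{\tau'},
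\]
where $\tilde\phi_{\tau'}$ is the reflection of an adapted kernel. This map between families is bounded in $\|\cdot\|_{1,1}$. If $g$ is supported in a slab of length $O(V\rho_i)$ in $t$, then Plancherel's theorem and the Cauchy--Schwarz inequality in $t$ give $\sum_{\tau'\subset\tau}\|g*\tilde\phi_{\tau'}\|_2^2\lesssim VH^{-2}\|g\|_2^2$. So on such functions the map has norm $\lesssim V^{1/2}$ in $\|\cdot\|_{2,2}$, and hence in $\|\cdot\|_{q,q}$.

The family $a_i^B$ is negligible outside $\Sigma^B=\{(\tau,z):z\in B+VU_\tau\}$, which lies in such a slab. Up to negligible terms, the values of $a_{i+1}^B$ on $\mathcal M_{i+1}^B$ depend only on the values of $a_i^B$ on
\[
\mathcal N^B=\{(\tau,z):\ |z-z'|_{\tau'}\le V\text{ for some }(\tau',z')\in\mathcal M_{i+1}^B\text{ with }\tau'\subset\tau\}.
\]
In view of (\ref{merge}) and the inductive hypothesis, it remains to estimate $a_i^{B'}$, for $B'\in\mathcal B_i$ with $B'\subset B$, on the set
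\[
\mathcal Z=(\mathcal N^B\cap\Sigma^{B'})\setminus\mathcal M_i^{B'} .
\]

Let $(\tau,z)\in\mathcal Z$ and $\theta\in C\tau$. For $x\in B'$, as $\theta$ ranges over $C\tau$, the value $P_{z-x}(\theta)$ varies by $O(H)$, while $\nabla P_{z-x}(\theta)$ is $O(w_{i+1})$ and varies by $O(Vw_i)$. Consider the set
\[
X(\theta,s)=\{x\in X\cap B':|P_x(\theta)-s|\le2C_1^{i+1}H\},\qquad s=P_z(\theta).
\]
All of its points are counted by $n_{i+1}^B(\tau',z')$, where $(\tau',z')$ is as in the definition of $\mathcal N^B$. So it has at most $H^{i\e}$ points. On the other hand, it contains the points counted by $n_i^{B'}(\tau,z)$. There are more than $H^{(i-1)\e}$ of these, and they satisfy $|\nabla P_z(\theta)-\nabla P_x(\theta)|\lesssim V^2w_i$. Consequently, for fixed $\tau,\theta,s$, the possible values of $\nabla P_z(\theta)$ form a set of measure $\lesssim H^\e(V^2w_i)^k$.

By (\ref{kernel}), writing $t=t_z$,
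\[
|a^{B'}_{i,\tau}(z)|\lesssim w_i^k\int_{C\tau}|F_t(\theta,P_z(\theta))|\,d\theta,
\]
where
\[
F_t(\theta,s)=\sum_{x\in X\cap B'}c_x\,\check\psi_2\Big(\frac{t_x-t}{\rho_i}\Big)\varphi(P_x(\theta)-s)
\]
and $\widehat\varphi=r^k\psi_0$. Apply Jensen's inequality, and for each $\theta$ use the coordinates $(P_z(\theta),\nabla P_z(\theta),t)$ for $z$. Since $t$ lies in an interval of length $O(V\rho_i)$, we get
\[
\|1_{\mathcal Z}\,a_i^{B'}\|_{q,q}^q\lesssim H^\e V^{2k+1}\sup_t\iint|F_t|^q\,ds\,d\theta\lesssim H^\e V^{2k+2}|X\cap B'| .
\]
The last step is Lemma \ref{forms}(ii), where $n\lesssim1$ if $X$ is $1$-separated. In general (\ref{onedim}) only gives $n\le b^{1/2}$, so we take $1$-separation to be part of the hypothesis on $X$, as it is in Proposition \ref{main} and in the application. This proves (\ref{induct}) for $i+1$.

Finally let $i=I$. Suppose that $(\tau,z)\notin\mathcal M_I^B$, $x\in X\cap B$ and $|x-z|_\tau\le V$. Then more than $H^2$ points $y$ satisfy $|P_{x-y}(\theta)|\lesssim H$ for all $\theta\in\tau$, so $x$ is exceptional. Thus $(a_I^B)$ is negligible outside $(\mathcal M_I^B)$. Since $V^{CI}\le H^{C'\e}$, the proposition follows from (\ref{induct}) and from (\ref{merge}) with $B=\R^{d+1}$. \qed

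\section{Proof of Theorem \ref{thm2}}\label{s6}

Let $\eta$ be a Schwartz function on $\R$ with bounded spectrum and $|\eta|\ge1$ on $[1,2]$. Let $\psi$ be a smooth cutoff to a small sector of $\{|\xi|\approx1\}$. We first prove that
\begin{equation}\label{dyadic}
f=R^{-k/2}\eta(t/R)e^{it|D|}\psi(D)u\quad\text{satisfies}\quad\|f\|_p^p\lesssim R^{-k}\|u\|_p^p
\end{equation}
for $p$ in the stated open ranges. We pass to the coordinates of Section \ref{s1}. Using a partition of unity in $\theta$ by translates of a product bump function, write $f=\E_\omega f_\omega$.

For any cube $\tau$, let $u^\tau$ be a smooth projection of $\psi(D)u$ to a sector slightly larger than the one corresponding to $\tau$. Interpolation between $L^2$ and $L^\infty$ gives $\sum_{\tau\in\Q_\rho}\|u^\tau\|_p^p\lesssim\|u\|_p^p$ for $p\ge2$. The function $f_\omega$ is the convolution of $\eta(t/R)e^{it|D|}u^\omega$ with an adapted kernel. By the usual $L^\infty$ bound for a single sector, conservation of energy and interpolation,
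\[
\|f_\omega\|_\infty\lesssim\|u\|_\infty,\qquad\|(f_\omega)\|_{p,p}^p\lesssim R^{-k}\|u\|_p^p\quad(p\ge2).
\]
So for $p>p_d$, (\ref{dyadic}) follows from Theorem \ref{thm1}.

\smallskip
\emph{The range $p>p_0$.} Assume (\ref{LS}). Let $|u|\le1_W$ and $K\ge1$, and let $X$ be a finite $1$-separated subset of $\{|f|\ge1/K\}$. By the Marcinkiewicz theorem it suffices to show that for every small $\e$
\begin{equation}\label{rwt}
|X|\lesssim K^{p_0+C\e}R^{-k}|W| .
\end{equation}
Choose $H\approx C_2K^C$, with $C$ and $C_2$ large, and let $b$ and $L$ be as in Proposition \ref{bottom}. We use Proposition \ref{main}, Lemma \ref{pairing} and Lemma \ref{forms} with a parameter much smaller than $\e$, so that their losses are $\lesssim H^\e$. If $R<L^4$, then (\ref{rwt}) follows directly from (\ref{LS}). So let $R\ge L^4$.

We first check (\ref{onedim}). Let $r\le L^2$ be a power of $4$. Let $\psi_B$ be a Schwartz function of size $\ge1$ on a ball $B$ of radius $r$, scaled to $B$, with spectrum in $\{|\xi|\lesssim1/r\}$. For a cube $\upsilon\in\Q_r$ we have $|f_\upsilon|\lesssim1$. Orthogonality of the $r^{k/2}$ subcubes of level $r^2$ gives $\|\psi_Bf_\upsilon\|_2^2\lesssim r^{d+1-k/2}$. By Theorem \ref{thm1} at level $r$, with the exponent $p_1=p_d+1$,
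\[
K^{-p_1}|X\cap B|\lesssim\|\psi_Bf\|_{p_1}^{p_1}\lesssim r^{-h}r^{d+1-k/2}=r .
\]
Thus (\ref{onedim}) holds by the choice of $H$.

Next we estimate $f_{\tau'}$. It is obtained from $L^{-k/2}\eta(t/R)e^{it|D|}u^{\tau'}$ by a multiplier which is a product of functions of bounded variation of the ratios $\theta_j$. Each factor is an average of half-space multipliers, so the product is uniformly bounded on $L^{p_0}$. Apply Lemma \ref{forms}(i) with $\alpha=(L/R)^{1/2}$ and $T=2^jL$, $j\ge0$, and use the decay of $\eta$. This gives
\[
\|f_{\tau'}\|_{p_0}\lesssim H^\e L^{-k/2}R^{1/p_0}\|u^{\tau'}\|_{p_0}.
\]
Since $kp_0/2=h+k/2=k+1$, it follows that
\begin{equation}\label{top}
\|(f_{\tau'})\|_{p_0,p_0}^{p_0}\lesssim H^{C\e}R^{-k}|W| .
\end{equation}

Apply Proposition \ref{main} to $X$, and put $f^E_\omega=(1_{E_\omega}f_\omega)*\phi_\omega$. Then $\|(f^E_\omega)\|_{s,2}^s\lesssim L^{-c}|X|$ for $2\le s<\infty$. Choose $|c_x|=1$ with $c_xf(x)=|f(x)|$. By (\ref{pair2}), applied to $f-f^E$,
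\[
|X|/K\lesssim|\langle\Pi f,a\rangle|+|\langle\Pi f^E,a\rangle|+\sum_{x\in X}|f^E(x)|+L^{-c/2}|X| .
\]
The second term on the right is $\lesssim H^{-c'}|X|$, for some $c'=c'(d)>0$, by (\ref{pair1}). So is the third, by H\"older's inequality and Theorem \ref{thm1} with the exponent $p_1$. For the first term, Proposition \ref{bottom}, Proposition \ref{main}(b) and (\ref{top}) give
\begin{align*}
|\langle\Pi f,a\rangle|&\le\|\Pi f\|_{p_0,p_0}\|a'\|_{q_0,q_0}+\|\Pi f\|_{\infty,\infty}\|a''\|_{1,1}\\
&\lesssim H^{C\e}(R^{-k}|W|)^{1/p_0}|X|^{1/q_0}+H^{-c}|X| .
\end{align*}
The terms proportional to $|X|$ are absorbed by the choice of $H$. This proves (\ref{rwt}), and with it (\ref{dyadic}).

\smallskip
\emph{Summing the frequencies.} We use the sharp function, following \cite{PRS}. Let $f=\sum_{j\ge0}f_j$ now be the Littlewood--Paley decomposition of the initial data; we may assume that the sum is finite. Put $F_j=\eta(t)e^{it|D|}f_j$ and $F=\sum_jF_j$. Rescaling (\ref{dyadic}) gives
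\begin{equation}\label{Fj}
\|F_j\|_p\lesssim2^{j\alpha(p)}\|f_j\|_p,\qquad\alpha(p)=\frac k2-\frac dp ,
\end{equation}
throughout the open range. (The case $j=0$ is elementary.)

Let $M_rF(z)$ be the average of $|F|$ over $B(z,r)$. For $2^{-j}\le r\le2$ we have $\|M_rF_j\|_\infty\lesssim r^{-k/2}\|f_j\|_\infty$. To see this, take a ball of radius $r$ centred at time $t$. The data outside the $Cr$-neighbourhood of the corresponding sphere of radius $|t|$ contribute $O(2^{jk/2}(2^jr)^{-J}\|f_j\|_\infty)$, by the decay of the kernel and of $\eta$. That neighbourhood has measure $\lesssim r(1+|t|)^k$, and for the data inside it we use conservation of energy. Interpolating with (\ref{Fj}) at an exponent slightly below $p$, we get for some $\delta>0$
\begin{equation}\label{gain}
\|M_{2^{n-j}}F_j\|_p\lesssim2^{-\delta n}2^{j\alpha(p)}\|f_j\|_p,\qquad0\le n\le j+1 .
\end{equation}

On a ball of radius $2^{-l}\le1$, we estimate the mean oscillation of $F_j$ by its average if $j\ge l$, and by its gradient if $j<l$. Larger balls are handled by the Hardy--Littlewood maximal operator $\mathcal M$. Thus
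\[
F^\#\lesssim\sum_{n\ge1}\Big(\sup_{j\ge n-1}M_{2^{n-j}}F_j+2^{-n}\sup_j2^{-j}\sup_{B(\cdot,2^{-j})}|\nabla F_j|\Big)+\mathcal M\Big(\sum_jM_1F_j\Big).
\]
Replace the suprema over $j$ by $\ell^p$ norms. For the gradient terms use (\ref{Fj}) and the fact that $F_j$ has spectrum in a ball of radius $O(2^j)$. For the other terms use (\ref{gain}). By the Fefferman--Stein theorem,
\[
\|F\|_p\lesssim\|F^\#\|_p\lesssim\Big(\sum_j2^{jp\alpha(p)}\|f_j\|_p^p\Big)^{1/p}\lesssim\|f\|_{p,\alpha(p)},
\]
where the last step uses $p\ge2$. \qed

\end{document}
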